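\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\a{{\mathfrak a}}
\let\phi=\varphi
\DeclareMathOperator{\gp}{gp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Coker}{Coker}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}

\begin{document}

\title[Vector bundles on affine toric varieties]{Polynomial bounds for vector bundles\\ on affine toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

\subsection{Statements}
Gubeladze \cite{Gu1} proved that finitely generated projective modules over $k[M]$ are free for every field $k$ and every seminormal affine monoid $M$. In particular, vector bundles on affine toric varieties are trivial. This settled Anderson's conjecture and extended the Quillen--Suslin theorem \cite{Q,Su1}. Here we treat the quantitative problem: how large must the degrees in a basis be, and how hard is it to find one?

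For polynomial rings over infinite fields, bounds go back to Fitchas and Galligo \cite{FG}. Caniglia et al.\ \cite{C} complete a unimodular matrix with $r$ rows and entries of degree $<D$ in $m$ variables by means of a matrix of degree $(rD)^{O(m)}$. Their bound for the running time is exponential in $r^2$. See also \cite{ADS,CDM}. For monoid rings there is an algorithm of Laubenbacher and Woodburn \cite{LW}, and for monomial quotients of polynomial rings one of Laubenbacher and Schlauch \cite{LS}. As far as we know, no polynomial bound for the degrees or for the running time has been available for singular toric varieties.

We obtain both bounds, over all fields. The \emph{degree} of a Laurent polynomial is the largest $\ell^1$-norm of its exponent vectors, and the degree of a matrix is the largest degree of its entries. The letter $J$ always denotes a matrix of the form $\operatorname{diag}(1_r,0)$.

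\begin{theorem}\label{main}
For all $m$ and $p$ there is a constant $c=c(m,p)$ with the following property. Let $k$ be a field, $n,D,H\geq1$, and
$$
M=\{x\in\ZZ^m\mid \sigma_1(x)\geq0,\ \ldots,\ \sigma_p(x)\geq0\},
$$
where the $\sigma_i$ are linear forms with integer coefficients of absolute value $\leq H$. Let $E\in\Mat_n(k[M])$ be an idempotent matrix of degree $\leq D$.
\begin{itemize}
\item[(a)] There is $U\in\GL_n(k[M])$ such that $UEU^{-1}=J$ and
$$\deg U,\ \deg U^{-1}\leq(n+D+H)^c.$$
\item[(b)] A deterministic algorithm computes such $U$ and $U^{-1}$ from $E$ and the $\sigma_i$ in at most $(n+D+H)^c$ operations.
\end{itemize}
\end{theorem}

An \emph{operation} is an arithmetic operation or a zero test in $k$, or a bit operation. Every normal affine monoid is isomorphic to some $M$ as above. Thus the exponent depends only on the dimension of the toric variety and on the number of its invariant prime divisors.

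For a fixed monoid, normality can be weakened and monomial relations are allowed.

\begin{theorem}\label{semi}
Let $M\subset\ZZ^m$ be a seminormal affine monoid and $\a\subsetneq M$ an ideal, possibly empty. There is a constant $c=c(M,\a)$ such that, for every field $k$, the assertions \textup{(a)} and \textup{(b)} hold for idempotent matrices over $k[M]/k\a$, with the bound $(n+D)^c$.
\end{theorem}

Degrees in the quotient are those of the representatives supported outside $\a$. Stanley--Reisner rings are included; for these the freeness itself is due to Vorst \cite{Vo}. Seminormality cannot be dropped, as $k[t^2,t^3]$ shows.

\begin{corollary}\label{pres}
Fix $M$ and $\a$ as in Theorem \ref{semi}. Given a matrix $A$ over $k[M]/k\a$, one can decide whether $\Coker A$ is projective, and compute a basis if it is. The number of operations and the degree of the basis are bounded by a polynomial in the size and the degree of $A$.
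\end{corollary}

We make no attempt to optimize $c$. For polynomial rings over infinite fields the exponents in the degree bounds quoted above are much better than ours.

\subsection{Deleting a facet}
Gubeladze's \emph{pyramidal descent} (\cite{Gu1}; see also \cite{Sw2} and \cite[\S5]{Gu3}) cuts pyramids off a cross section of the cone of $M$ until what remains lies in a unimodular simplex. Each cut uses localization at a maximal ideal and approximation of the interior of the cone. The number of cuts comes from a separate argument in convex geometry.

We keep the idea of descending to a smaller monoid, but we induct on the number of inequalities. After deleting $\sigma_p\geq0$ the module becomes free. One Toeplitz determinant turns its basis into a basis over $k[M][1/s]$, where $1-s$ is supported in the relative interior of the deleted facet. The module then descends in a single step to a pyramid of lattice height one over that facet. The ring of this pyramid is a polynomial extension of the ring of the facet. We do not use the freeness theorem of \cite{Gu1}, so the argument also gives a short proof of it.

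\subsection{Contents}
The descent formula is in \S\ref{LOC}. Polynomial and Laurent polynomial rings are treated in \S\ref{FREE}. In \S\ref{FACE} we normalize matrices along faces, and \S\ref{FACT} contains the factorization lemma. Theorem \ref{main} is proved in \S\ref{PYR}, and Theorem \ref{semi} and Corollary \ref{pres} in \S\ref{SEMI}.

\subsection{Preliminaries}\label{prel}
Rings are commutative and $\ZZ_+=\{0,1,2,\ldots\}$. An \emph{affine monoid} is a finitely generated submonoid $M\subset\ZZ^m$, and $\gp(M)$ is the group it generates. It is \emph{seminormal} if $x\in\gp(M)$ and $2x,3x\in M$ imply $x\in M$. For a ring $R$ and a subset $S\subset\ZZ^m$ we write $RS\subset R[\ZZ^m]$ for the $R$-span of the monomials from $S$. Our coefficient rings $R$ will be polynomial rings over $k$. Their variables count towards degrees, while supports are always taken in $\ZZ^m$. An invertible matrix is always given together with its inverse.

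A deterministic construction is called \emph{polynomial} if there is a constant $c$ with the following property. Whenever the matrix sizes, the degrees and the absolute values of the coefficients of the linear forms in the input are $\leq\Delta$, where $\Delta\geq2$, the same quantities for the output and the number of operations are $\leq\Delta^c$. The constant may depend on the numbers of variables and of inequalities, and in \S\ref{SEMI} on $M$ and $\a$. It never depends on $k$. A composite of a bounded number of polynomial constructions is polynomial.

We use the following standard facts.

(P1) A Laurent polynomial of degree $\leq\Delta$ in $m$ variables has at most $(2\Delta+1)^m$ terms. Hence sums and products of polynomially many matrices, substitutions, and exact divisions of polynomials are polynomial constructions. The same holds for determinants and adjugates, by the division free algorithm of \cite{Be}.

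(P2) Let $g_1,\ldots,g_l\in k[x_1,\ldots,x_b]$ have degree $\leq\Delta$, where $\Delta\geq3$. If they have no common zero over the algebraic closure $\bar k$, then $\sum a_ig_i=1$ for some polynomials $a_i$ with $\deg a_ig_i\leq2\Delta^b$ (Koll\'ar \cite{Ko}). So, for fixed $b$, a linear system over $k$ of size polynomial in $l$ and $\Delta$ decides whether there is a common zero, and yields the $a_i$ if there is none. After adjoining $1-zg$, with $z$ a new variable, it also decides whether there is a common zero at which a given polynomial $g$ does not vanish.

(P3) Let $\sigma\neq0$ be an integral linear form on $\ZZ^m$. There is a change of basis of $\ZZ^m$ which makes $\sigma$ a positive multiple of the last coordinate. Its matrix and the inverse matrix have entries polynomially bounded in the coefficients of $\sigma$. It is found by $m-1$ applications of the extended Euclidean algorithm.

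\section{Localizations}\label{LOC}

An \emph{isomorphism} between idempotent matrices $E$ and $E'$, of possibly different sizes, is a pair of matrices $(\alpha,\beta)$ with $\alpha\beta=E$ and $\beta\alpha=E'$. Isomorphisms are composed by matrix multiplication. A \emph{trivialization} of $E$ is an isomorphism between $E$ and some $1_r$. A \emph{diagonalization} of $E$ is an invertible matrix $U$ with $UE=JU$.

A diagonalization gives trivializations of $E$ and of $1-E$. Conversely, trivializations $(\phi,\psi)$ of $E$ and $(\phi',\psi')$ of $1-E$ give the diagonalization
$$
U=\begin{pmatrix}\psi\\ \psi'\end{pmatrix},\qquad U^{-1}=\begin{pmatrix}\phi&\phi'\end{pmatrix}.
$$
So, over a given ring, one of the two problems has a polynomial solution if and only if the other has.

Let $B$ be a domain and $0\neq s\in B$. An \emph{$s$-trivialization} of an idempotent $E\in\Mat_n(B)$ is a pair of matrices $(\phi,\psi)$ over $B$ such that
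$$
\phi\psi=sE,\qquad\psi\phi=s1_r.
$$
These equations imply $E\phi=\phi$ and $\psi E=\psi$.

\begin{lemma}\label{G}
For $X\in\Mat_n(B)$ put $G=EXJ+(1-E)X(1-J)$, where $J$ has rank $r$. If $s=\det G\neq0$, then the first $r$ columns of $G$ and the first $r$ rows of $\adj G$ form an $s$-trivialization of $E$.
\end{lemma}

\begin{proof}
We have $(\adj G)G=s1_n$. Since $GJ=EG$, we also have $GJ\adj G=sE$.
\end{proof}

The next lemma is patching in a Karoubi square, written out as a formula. The use of such squares for monoid rings is taken from \cite{Sw2} and \cite[\S4]{Gu3}.

\begin{lemma}\label{desc}
Let $A\subset B$ be a subring, $f\in A$, and let $(\phi,\psi)$ be a $(1-f)$-trivialization of $E$. Assume that $h=f^q$, $q\geq1$, is such that $hE$, $h\phi$ and $h\psi$ have entries in $A$. Put $g=1+f+\cdots+f^{2q-1}$ and
$$
\alpha=\begin{pmatrix}hE&\phi\end{pmatrix},\qquad
\beta=\begin{pmatrix}hE\\ g\psi\end{pmatrix}.
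$$
Then $E'=\beta\alpha$ is an idempotent matrix over $A$, and $(\alpha,\beta)$ is an isomorphism between $E$ and $E'$ over $B$.
\end{lemma}

\begin{proof}
We have $\alpha\beta=\big(h^2+g(1-f)\big)E=E$. Since $E\alpha=\alpha$, the matrix $\beta\alpha$ is idempotent. It equals
$$
\begin{pmatrix}h^2E&h\phi\\ gh\psi&g(1-f)1_r\end{pmatrix},
$$
which has entries in $A$.
\end{proof}

\section{Polynomial and Laurent polynomial rings}\label{FREE}

Our induction starts with the Quillen--Suslin theorem and its Laurent version \cite{Su2,Sw1}. We need them over every field, and with a number of operations polynomial in the rank too, so we include proofs. They are quantitative forms of classical arguments: the substitutions of Nagata, Suslin and Swan, Horrocks' theorem \cite{Ho}, and Quillen's patching \cite{Q}.

\begin{lemma}\label{monic}
Let $B$ be $k[t,x_1,\ldots,x_b]$ or $k[t^{\pm1},y_1^{\pm1},\ldots,y_a^{\pm1},x_1,\ldots,x_b]$. There is a polynomial construction which assigns to an idempotent $E\in\Mat_n(B)$ an automorphism $\theta$ of $B$, its inverse, and an $s$-trivialization of $\theta(E)$ such that the highest power of $t$ in $s$ has coefficient $1$.
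\end{lemma}

\begin{proof}
Let $E(1)$ be the value of $E$ when all variables equal $1$. Choose $X\in\GL_n(k)$ with $E(1)X=XJ$. The matrix $G$ of Lemma \ref{G} satisfies $G(1)=X$. So we obtain an $s_0$-trivialization $(\phi,\psi)$ with $s_0=\det G\neq0$.

Put $e=2\deg s_0+1$, and $a=0$ in the first case. Define
$$
\theta(t)=t,\qquad\theta(y_i)=y_it^{e^i},\qquad\theta(x_j)=x_j+t^{e^{a+j}}.
$$
The highest term in $t$ of $\theta(t^{l}y^ux^v)$ is $y^ut^N$, where $N=l+\sum u_ie^i+\sum v_je^{a+j}$. The numbers $N$ are different for different monomials of $s_0$. Hence the leading coefficient of $\theta(s_0)$ is a unit. Divide $\theta(s_0)$ and $\theta(\phi)$ by it.
\end{proof}

\begin{proposition}\label{poly}
Idempotent matrices over $k[\ZZ_+^b]$ can be trivialized by a polynomial construction.
\end{proposition}

\begin{proof}
For $b=0$ this is linear algebra. Put $R=k[x_1,\ldots,x_b]$ and $B=R[t]$, and let $E=E(t)\in\Mat_n(B)$ be idempotent. By Lemma \ref{monic} we may assume that $E$ has an $f$-trivialization $(\phi,\psi)$ with $f$ monic in $t$, of degree $\ell$. If $\ell=0$ we are done. Otherwise, by induction on $b$, it is enough to construct an isomorphism between $E(t)$ and $E(0)$.

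\emph{Step 1.} Consider the map
$$
\bar\phi\colon B^r\to(B/fB)^n=R^{n\ell}
$$
induced by $\phi$. Its kernel is $K=\psi B^n$. Indeed, $\phi\psi=fE$, and $\phi u=fv$ implies $fu=\psi\phi u=f\psi v$.

Order the vectors $t^je_i\in B^r$ first by $j$ and then by $i$. Let $\Phi$ be the matrix over $R$ with columns $\bar\phi(t^je_i)$, $j<\ell$, in this order. These columns generate the image of $\bar\phi$ over $R$.

The computation of the kernel remains valid after specializing at any $\xi\in\bar k^b$. So the ranks of the two $\bar k$-linear maps induced modulo $f(\xi,t)$ by $\phi$ and $\psi$ add up to $r\ell$. Both ranks are lower semicontinuous in $\xi$, hence both are constant. In particular, every $\Phi(\xi)$ has the same rank as $\Phi$ has over the field of fractions of $R$.

\emph{Step 2.} Given $\xi$, select the columns of $\Phi(\xi)$ which are not linear combinations of the preceding ones. Multiplication by $t$ preserves our order. So the selected columns correspond to a set of the form
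$$
\Sigma=\{t^je_i\mid 1\leq i\leq r,\ 0\leq j<\kappa_i\}.
$$
(This is the usual selection of Kronecker indices in control theory.) Let $\delta\in R$ be a maximal minor of the selected columns of $\Phi$ with $\delta(\xi)\neq0$, the empty minor being $1$. We call $\delta$ \emph{a minor of $\xi$}. From $\Sigma$ and this minor we construct a $\delta^e$-trivialization of $E$, with $e$ polynomially bounded.

By Step 1 and Cramer's rule, each $\delta\bar\phi(t^{\kappa_i}e_i)$ is a linear combination of $\bar\phi(\Sigma)$ whose coefficients are explicit determinants over $R$. This gives vectors
$$
w_i\in K,\qquad w_i\equiv\delta t^{\kappa_i}e_i\pmod{R\Sigma}.
$$
Let $W\in\Mat_r(B)$ have the columns $w_i$. The $R_\delta$-module $R_\delta\Sigma+WB_\delta^r$ contains all $e_i$ and is stable under $t$, so it equals $B_\delta^r$. As $\bar\phi$ is injective on $R_\delta\Sigma$, we get $K_\delta=WB_\delta^r$. Since $K\supset fB^r$, it follows that $\det W\neq0$.

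Thus $\phi W/f$ has entries in $B$ and $W^{-1}\psi$ has entries in $B_\delta$. The two products of these matrices are $E$ and $1_r$. The reduced denominators in $W^{-1}\psi$ divide both $\det W$ and a power of $\delta$. So they divide $\delta^e$ for $e=1+\deg\det W$. The desired $\delta^e$-trivialization is
$$
\big(\phi W/f,\ \ \delta^e(\adj W)\psi/\det W\big).
$$

\emph{Step 3.} Next we find polynomially many such minors without a common zero. Suppose that $\delta_1,\ldots,\delta_j$ have been found and that their zero set $V\subset\bar k^b$ is not empty. (For $j=0$ we have $V=\bar k^b$.) We compute a minor of some point of $V$.

Go through the columns of $\Phi$ in order. Keep a square submatrix, initially empty, and a polynomial $g$, initially $1$. For the current column, use (P2) to test whether bordering the submatrix by this column and some further row gives a determinant which is not identically zero on $V\cap\{g\neq0\}$. If so, pass to this bordered submatrix and multiply $g$ by its determinant. If not, skip the column.

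At the end $V\cap\{g\neq0\}$ is not empty. At any of its points $\xi$ the chosen columns are independent, and each skipped column depends on the ones chosen before it. Hence the final determinant $\delta_{j+1}$ is a minor of $\xi$.

This minor does not vanish identically on $V$, so it is not in the $k$-span of $\delta_1,\ldots,\delta_j$. All minors of $\Phi$ have degree at most $\Delta=r\ell\deg\Phi$. Therefore $V$ becomes empty after at most $(\Delta+1)^b$ rounds.

\emph{Step 4.} By Steps 2 and 3 and (P2) we now have $s_i$-trivializations $(\phi_i,\psi_i)$ of $E$ and elements $a_i$, $1\leq i\leq l$, with $s_i,a_i\in R$ and $\sum a_is_i=1$. Their number and degrees are polynomially bounded. Put $t_i=(a_1s_1+\cdots+a_is_i)t$, so that $t_0=0$ and $t_l=t$, and
$$
\alpha_i=\phi_i(t_i)\psi_i(t_{i-1})/s_i,\qquad
\beta_i=\phi_i(t_{i-1})\psi_i(t_i)/s_i.
$$
These matrices have entries in $B$, because $t_i\equiv t_{i-1}$ and $\phi_i\psi_i\equiv0$ modulo $s_i$. They satisfy $\alpha_i\beta_i=E(t_i)$ and $\beta_i\alpha_i=E(t_{i-1})$. So $(\alpha_l\cdots\alpha_1,\ \beta_1\cdots\beta_l)$ is an isomorphism between $E(t)$ and $E(0)$. By (P1) the whole construction is polynomial.
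\end{proof}

\begin{proposition}\label{laur}
Idempotent matrices over $k[\ZZ^a\times\ZZ_+^b]$ can be trivialized by a polynomial construction.
\end{proposition}

\begin{proof}
We use induction on $a$, for all $b$. The case $a=0$ is Proposition \ref{poly}. For $a>0$ write the ring as $B=k[t^{\pm1},y^{\pm1},x]$ and put $A=k[t^{-1},y^{\pm1},x]$.

Apply Lemma \ref{monic}, and divide $s$ and $\phi$ by the highest power of $t$ in $s$. We get a $(1-f)$-trivialization $(\phi,\psi)$ of $\theta(E)$ with $f\in t^{-1}A$. Lemma \ref{desc} applies with any $q\geq1$ that bounds the degrees of $\theta(E)$, $\phi$ and $\psi$. It gives an isomorphism between $\theta(E)$ and an idempotent over $A\cong k[\ZZ^{a-1}\times\ZZ_+^{b+1}]$. Trivialize the latter, compose, and apply $\theta^{-1}$.
\end{proof}

\section{Faces}\label{FACE}

Let $L$ be an affine monoid and $R$ a polynomial ring over $k$. A \emph{face} of $L$ is a submonoid $F=L\cap\{\sigma=0\}$, where $\sigma$ is a linear form which is nonnegative on $L$. Deleting the monomials outside $F$ is a ring retraction
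$$
\pi_F\colon R[L]\to R[F]\subset R[L].
$$
These retractions commute with each other and do not increase degrees. The next lemma is the matrix form of the Milnor patching along faces used in \cite{Gu1,Sw2}.

\begin{lemma}\label{face}
Let $F_1,\ldots,F_l$ be faces of $L$, with $l\geq1$ bounded, and put $\pi_i=\pi_{F_i}$. Let $E\in\Mat_n(R[L])$.
\begin{itemize}
\item[(a)] Assume $\pi_i(E)=J$ for all $i$. A polynomial construction turns any diagonalization of $E$ into a diagonalization $U$ such that $UE=JU$ and $\pi_i(U)=1$ for all $i$.
\item[(b)] Assume that idempotents over each $R[F_i]$ can be diagonalized by a polynomial construction, and that all $\pi_i(E)$ are idempotent. A polynomial construction gives $W\in\GL_n(R[L])$ and $J$ such that $\pi_i(WEW^{-1})=J$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $UE=J'U$ be the given diagonalization. Applying $\pi_i$ we see that $J'=J$ and that $\pi_i(U)$ commutes with $J$. So $U'=\pi_i(U)^{-1}U$ is again a diagonalization, and $\pi_i(U')=1$. If $\pi_j(U)=1$, then also $\pi_j(U')=1$. Make this replacement for $i=1,\ldots,l$ in turn.

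(b) For $l=1$ take a diagonalization of $\pi_1(E)$ over $R[F_1]$. For $l>1$ we may assume by induction that $\pi_i(E)=J$ for $i<l$. Take a diagonalization $W\in\GL_n(R[F_l])$ of $\pi_l(E)$. Apply (a) to it, with the faces $F_1,\ldots,F_{l-1}$. The replacements keep $W$ in $\GL_n(R[F_l])$. Afterwards $W\pi_l(E)=JW$ and $\pi_i(W)=1$ for $i<l$. So $W$ has the required property.
\end{proof}

\section{Factorization}\label{FACT}

The following is a factorization of Birkhoff type. Related factorizations over localized rings were used by Suslin \cite{Su2} and, for polarized monoids, by Gubeladze (\cite{Gu2}, \cite[Lemma 9.1]{Gu3}). Here it is computed from a finite section of a Toeplitz matrix, as in Wiener--Hopf theory. This controls the degrees and the supports simultaneously.

\begin{lemma}\label{fact}
Let $R$ be a polynomial ring over $k$, let $S\subset\ZZ^m\setminus\{0\}$ be closed under addition, and let $\sigma$ be an integral linear form. Put
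$$S_+=S\cap\{\sigma\geq0\},\qquad S_-=S\cap\{\sigma\leq0\}.$$
Assume that $U$ and $U^{-1}$ belong to $1+\Mat_n(RS)$. Then there is a matrix $X$ with
$$
X\in1+\Mat_n(RS_+),\qquad UX\in1+\Mat_n(RS_-).
$$
It is obtained from $U$, $U^{-1}$ and $\sigma$ by a polynomial construction.
\end{lemma}

The matrix $X$ is not claimed to be invertible.

\begin{proof}
Grade $R[\ZZ^m]$ by $\sigma$, and call this grading the \emph{weight}. Note that $R+RS$ is a graded subring and $RS$ is a graded ideal in it. Write $U=1+\sum_jU_j$, where $U_j\in\Mat_n(RS)$ has weight $j$. Choose the least $q\geq1$ such that all monomials of $U^{-1}$ have weight $\geq-q$. Consider the $nq\times nq$ block matrix
$$
T=1+(U_{i-j})_{1\leq i,j\leq q}.
$$
Its block $(i,j)$ has weight $i-j$. Hence $\delta=\det T\in1+RS$ has weight $0$, and the block $(i,j)$ of $\adj T$ has weight $i-j$. Define
$$
\begin{pmatrix}Y_1\\ \vdots\\ Y_q\end{pmatrix}
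=-(\adj T)\begin{pmatrix}U_1\\ \vdots\\ U_q\end{pmatrix},
\qquad Y=\delta1_n+Y_1+\cdots+Y_q.
$$
Then $Y_i\in\Mat_n(RS)$ has weight $i$, and so $Y\in1+\Mat_n(RS_+)$. For $1\leq i\leq q$ the component of weight $i$ in $UY$ is
$$
\delta U_i+Y_i+\sum_{j=1}^qU_{i-j}Y_j=0.
$$
Therefore $UY=Z+Z'$, where $Z\in1+\Mat_n(RS_-)$ and $Z'\in\Mat_n(RS)$ involves only weights $>q$. Put
$$
X=U^{-1}Z=Y-U^{-1}Z'.
$$
By the choice of $q$, the matrix $U^{-1}Z'$ has entries in $RS_+$. So $X$ has both properties. The number $q$ is polynomially bounded, and (P1) applies.
\end{proof}

\section{Descent to a pyramid}\label{PYR}

Theorem \ref{main} is the case $b=0$ of the following statement.

\begin{theorem}\label{ind}
Fix $m$, $p$ and $b$, and put $R=k[\ZZ_+^b]$. There is a polynomial construction which, given integral linear forms $\sigma_1,\ldots,\sigma_p$ on $\ZZ^m$ and an idempotent matrix $E$ over $R[M]$, where
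$$M=\{x\in\ZZ^m\mid\sigma_i(x)\geq0\ \text{for all}\ i\},$$
produces a trivialization of $E$.
\end{theorem}

\begin{proof}
We use induction on $p$, for all $m$ and $b$ at once. The case $p=0$ is Proposition \ref{laur}. Zero forms can be discarded. By (P3) we may then assume that $\sigma_p$ is the last coordinate. If $p=1$, then $M=\ZZ^{m-1}\times\ZZ_+$ and Proposition \ref{laur} applies again. So let $p\geq2$, and let $H$ be the largest absolute value of a coefficient of the forms in the new coordinates. Put
\begin{align*}
F_i&=M\cap\{\sigma_i=0\},\\
L&=\{x\in\ZZ^m\mid\sigma_i(x)\geq0\ \text{for}\ i<p\},\\
S&=\{x\in\ZZ^m\mid\sigma_i(x)\geq1\ \text{for}\ i<p\}.
\end{align*}
The induction hypothesis applies to $L$. By (P3) it also applies to each $F_i$, which is given by $p-1$ inequalities in the lattice $\{\sigma_i=0\}$. The set $S$ is closed under addition, and $0\notin S$ because $p\geq2$.

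\emph{Step 1.} By Lemma \ref{face}(b) we may assume that $\pi_{F_i}(E)=J$ for all $i<p$. Diagonalize $E$ over the larger ring $R[L]$. The retraction of $R[L]$ belonging to the face $L\cap\{\sigma_i=0\}$ extends $\pi_{F_i}$. So Lemma \ref{face}(a), applied to these $p-1$ faces of $L$, gives a matrix $U$ with
$$
UE=JU,\qquad U,\ U^{-1}\in1+\Mat_n(RS).
$$
Being a unit of $R[\ZZ^m]$, the determinant of $U$ is a scalar multiple of a monomial. It also lies in $1+RS$. Hence $\det U=1$.

\emph{Step 2.} Apply Lemma \ref{fact} with $\sigma=\sigma_p$, and put $Z=UX$. Since $S_+\subset M$, the matrices $X$ and
$$
G=EXJ+(1-E)X(1-J)
$$
have entries in $R[M]$. On the other hand,
$$
UG=JZJ+(1-J)Z(1-J)\in1+\Mat_n(RS_-).
$$
Consequently $\det G=\det UG$ lies both in $R[M]$ and in $1+RS_-$. As $M\cap S_-=S\cap F_p$, this means that
$$
\det G=1-f,\qquad f\in R(S\cap F_p).
$$
In particular $\det G\neq0$, and Lemma \ref{G} gives a $(1-f)$-trivialization $(\phi,\psi)$ of $E$. If $f=0$ we are done.

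\emph{Step 3.} Otherwise pick $u$ in the support of $f$ and put $w=e_m+Hu$, where $e_m$ is the last basis vector of $\ZZ^m$. Then $\sigma_p(w)=1$, and $\sigma_i(w)\geq-H+H=0$ for $i<p$. So $w\in M$, and its norm is polynomially bounded. Consider the pyramid
$$
N=F_p+\ZZ_+w\subset M.
$$
A vector $x\in\ZZ^m$ lies in $N$ if and only if $\sigma_p(x)\geq0$ and $x-\sigma_p(x)w\in F_p$. Thus
$$
N=\{x\in\ZZ^m\mid\sigma_p(x)\geq0,\ \ \sigma_i(x)\geq\sigma_i(w)\sigma_p(x)\ \text{for}\ i<p\}.
$$
Let $q$ be the least positive integer with $q\geq\sigma_i(w)\sigma_p(x)$ for all $i<p$ and all $x$ in the supports of $E$, $\phi$ and $\psi$. It is polynomially bounded.

Every $y$ in the support of $f^q$ satisfies $\sigma_p(y)=0$, and $\sigma_i(y)\geq q$ for $i<p$. For $x$ as above we get
$$
\sigma_p(x+y)\geq0,\qquad\sigma_i(x+y)\geq q\geq\sigma_i(w)\sigma_p(x+y)\quad(i<p),
$$
that is, $x+y\in N$. Hence $f^qE$, $f^q\phi$ and $f^q\psi$ have entries in $R[N]$. Also $f\in R[N]$. Lemma \ref{desc} now gives an idempotent $E'$ over $R[N]$ and an isomorphism between $E$ and $E'$ over $R[M]$.

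\emph{Step 4.} The sum $F_p+\ZZ_+w$ is direct. So $R[N]\cong R[z][F_p]$, where the variable $z$ corresponds to $w$. This isomorphism and its inverse multiply degrees by at most a polynomial factor. By the induction hypothesis for $(m-1,p-1,b+1)$ we can trivialize $E'$. Composing with the isomorphism of Step 3, we trivialize $E$.

We have composed a number of polynomial constructions which is bounded in terms of $p$. This completes the induction.
\end{proof}

The exponent produced by this proof grows with every inequality.

\begin{question}
Is there a degree bound of the form $C(M)\,(n+D)^{c(m)}$, with an exponent that depends only on the dimension?
\end{question}

\section{Seminormal monoids and monomial quotients}\label{SEMI}

In this section $M$ and $\a$ are fixed. Part (b) of the next lemma is well known \cite{Gu1,Sw2}.

\begin{lemma}\label{int}
Let $L$ be an affine monoid and let $x\in\gp(L)$ lie in the relative interior of $\RR_+L$.
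\begin{itemize}
\item[(a)] For every $y\in\gp(L)$ one has $jx-y\in L$ for all $j\gg0$.
\item[(b)] If $L$ is seminormal, then $x\in L$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g_1,\ldots,g_N$ generate $L$. Some positive multiple $qx$ is a combination of all the $g_i$ with positive integer coefficients. The finitely many elements $ix-y$, $0\leq i<q$, are integer combinations of the generators. Adding a large multiple of $qx$ makes all coefficients nonnegative. This proves (a).

If $x\notin L$, then by (a) there is a largest $j\geq1$ with $jx\notin L$. Then $2jx,3jx\in L$, so $L$ is not seminormal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{semi}]
\emph{Step 1.} First let $\a=\emptyset$. We use induction on the rank of $\gp(M)$. The normalization $\bar M=\RR_+M\cap\gp(M)$ is covered by Theorem \ref{main}, since choosing a basis of $\gp(M)$ changes degrees only by a bounded factor. If the cone $\RR_+M$ has no facets, then $M=\bar M$ by Lemma \ref{int}(b).

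Otherwise, the faces of $M$ cut out by the facets are seminormal of smaller rank. By Lemma \ref{face}(b) we may assume that $E$ retracts to $J$ on each of them. Diagonalize $E$ over $k[\bar M]$ and apply Lemma \ref{face}(a) to the facets of $\bar M$. We obtain a diagonalization $U$ such that $U-1$ and $U^{-1}-1$ are supported in the relative interior of the cone. By Lemma \ref{int}(b), $U\in\GL_n(k[M])$.

\emph{Step 2.} In general, let $F_1,\ldots,F_l$ be the faces of $M$ disjoint from $\a$. They are seminormal, and the group of units of $M$ is one of them. Lift $E$ to a matrix over $k[M]$ of the same degree. Its retractions to the $F_i$ are idempotent. By Step 1 and Lemma \ref{face}(b) we may assume that $E-J$ is supported in the ideal
$$
\mathfrak r=M\setminus(F_1\cup\cdots\cup F_l).
$$
For $x\in\mathfrak r$, the smallest face containing $x$ meets $\a$. By Lemma \ref{int}(a), applied to this face, a positive multiple of $x$ lies in $\a$. Since $\mathfrak r$ is finitely generated as an ideal, $k\mathfrak r/k\a$ is nilpotent, of an order independent of $k$.

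Over $k[M]/k\a$ the matrix $U=JE+(1-J)(1-E)$ satisfies $UE=JU$ and is congruent to $1$ modulo this nilpotent ideal. So it is inverted by a geometric series of bounded length.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pres}]
The module $\Coker A$ is projective if and only if there is a matrix $Y$ with $AYA=A$. In that case it is isomorphic to the image of the idempotent $1-AY$, to which Theorem \ref{semi} applies. So it suffices to show that, if $Y$ exists, it can be chosen of polynomially bounded degree. The search for $Y$ is then a linear system over $k$ of polynomial size.

We use Hermann's bound (see \cite[\S3]{As}): a solvable system of $l$ linear equations over $k[z_1,\ldots,z_N]$, with coefficients and right hand sides of degree $\leq\Delta$, where $\Delta\geq1$, has a solution of degree $\leq(2l\Delta)^{2^N}$.

Generators $g_1,\ldots,g_N$ of $M$ present $k[M]/k\a$ as a quotient of $k[z_1,\ldots,z_N]$ by finitely many binomials and monomials, which do not depend on $k$. With additional unknowns for these relations, $AYA=A$ becomes a system as in Hermann's bound. It remains to see that every $x\in M$ is a sum of $O(\|x\|_1)$ generators, so that $A$ has a lift of degree $O(\deg A)$.

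By Gordan's lemma the monoid
$$
\Big\{(a,u,v)\in\ZZ_+^N\times\ZZ_+^m\times\ZZ_+^m\ \Big|\ \sum a_ig_i=u-v\Big\}
$$
is finitely generated. Let $x=x^+-x^-$ be the decomposition into positive and negative parts. Write some element $(a,x^+,x^-)$ of this monoid as a sum of its generators, and omit the summands with $u=v=0$. At most $\|x\|_1$ summands remain, and their sum gives the required representation of $x$.
\end{proof}

\end{document}
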